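\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bB}{\mathbf B}
\newcommand{\tB}{\widetilde B}

\begin{document}
\title{Spherical functions and a Plancherel theorem for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Plancherel theorem for every hyperbolic group, with an arbitrary
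self-adjoint convolution operator in the role of the Laplacian. Apart from
finitely many eigenspaces, the regular representation is the integral, against
Lebesgue measure, of the representations generated by the spherical functions of
this operator. For all but finitely many values of the spectral parameter, these
representations are finite sums of irreducible ones, their coefficients obey
sharp decay estimates, and asymptotic Schur orthogonality holds. Almost all the
irreducible constituents are representations on the Gromov boundary.
\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

\subsection{Around the Plancherel formula}
Let $G$ be a connected semisimple Lie group with finite center and maximal
compact subgroup $K$. By Harish-Chandra's theory, $L^2(G/K)$ is an integral of
irreducible representations against an absolutely continuous measure. These
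representations live on the boundary $G/P$, and they are generated by spherical
functions whose decay is known precisely.

A non-elementary hyperbolic group $\Gamma$ is not of type I, and its regular
representation has no preferred decomposition. One obtains a decomposition by
diagonalizing a self-adjoint convolution operator, for instance the adjacency
operator of a Cayley graph. The spectral theorem then attaches a representation
$\pi_E$ to almost every point $E$ of the spectrum, but says nothing about it.

\begin{question}
Does Harish-Chandra's picture hold for $\Gamma$? That is, is the spectral measure
absolutely continuous, how far are the $\pi_E$ from being irreducible, how do
their coefficients decay, and do they live on $\partial\Gamma$?
\end{question}

\subsection{From free groups to hyperbolic groups}
For the simple random walk on a free group the answer is due to Pytlik \cite{Py}
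and to Fig\`a-Talamanca and Picardello \cite{FTP}. Fig\`a-Talamanca and Steger
\cite{FTS} treated anisotropic nearest neighbor walks on trees. The Green function
of a periodic operator on a tree is algebraic \cite{Ao,ABS}, because removing a
vertex disconnects the tree.

On a general hyperbolic group two things are well understood. The first is the
family of representations attached to Patterson--Sullivan measures. The
quasi-regular ones are irreducible \cite{BM,Ga} and satisfy asymptotic Schur
orthogonality \cite{BG}, and Boyer \cite{Boy} found the decay of the spherical
functions of their real deformations, together with sharp forms of property RD.
These results do not decompose the regular representation. The second is the
Green function of a random walk up to the top of the spectrum, where it is
positive and Ancona's inequalities apply \cite{An,Go}. We work inside the
spectrum, where positivity is lost, and we use property RD in its place.

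\subsection{Results}
Let $\Gamma$ be an infinite hyperbolic group with word length $|\cdot|$ and spheres
$S_k$. Let $\A$ be the convolution algebra of functions $b$ such that
$\sum_g e^{2t|g|}|b(g)|^2<\infty$ for some $t>0$. It contains $\C\Gamma$. Fix
$a=a^*\in M_n(\A)$. It acts on $\ell^2(\Gamma)^n$ by right convolution, and so
commutes with the left regular representation $\lambda_\Gamma^{\oplus n}$. Write
$G_z=(a-z)^{-1}$ for the Green function, viewed as a function $\Gamma\to M_n(\C)$.
The \emph{spherical function} of parameter $E\in\R$ is
\[
\phi_E(g)=\lim_{\eta\downarrow0}\frac{G_{E+i\eta}(g)-G_{E-i\eta}(g)}{2\pi i}.
\]
When it exists it is positive definite. It then generates a unitary
representation $(\pi_E,\HH_E)$ with a cyclic family of vectors $\zeta_1,\dots,\zeta_n$.

\subsubsection{The Plancherel theorem}
\begin{theorem}\label{main}
There is a finite set $F\subset\R$ with the following properties.
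\begin{enumerate}
\item For $E\notin F$ the function $\phi_E$ exists, and each $\phi_E(g)$ is real
analytic in $E$.
\item For every $E\notin F$, the representation $\pi_E$ is a finite direct sum of
irreducible tempered representations.
\item There is a unitary equivalence, under which $a$ becomes multiplication by $E$,
\[
\lambda_\Gamma^{\oplus n}\;\simeq\;\bigoplus_{E\in F}\ker(a-E)\;\oplus\int_\R^\oplus\pi_E\,dE .
\]
\end{enumerate}
\end{theorem}

\begin{coro}\label{torsionfree}
If $\Gamma$ is torsion-free and $a=a^*\in\C\Gamma$ is not a scalar, then
$\lambda_\Gamma\simeq\int^\oplus\pi_E\,dE$, with no discrete part.
\end{coro}

\begin{remark}
Finite sums cannot be avoided. If $a$ is a real polynomial in the adjacency operator
of a free group, then $\pi_E$ has one summand for each preimage of $E$ in the
spectrum of that operator.
\end{remark}

\subsubsection{Decay and orthogonality}
The \emph{Poisson transform} of $\xi\in\HH_E$ is the function
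$\PP\xi(g)=(\langle\xi,\pi_E(g)\zeta_i\rangle)_{i\le n}$. The rows of $\phi_E$ are the
$\PP\zeta_i$. A vector $\zeta$ of a unitary representation $\rho$ is called
\emph{tame} if $\sup_k\sum_{g\in S_k}|\langle\xi,\rho(g)\zeta\rangle|^2\le C_\zeta\|\xi\|^2$
for all $\xi$. Property RD alone would give this bound with an extra factor $(1+k)^2$.

\begin{theorem}\label{decay}
Let $E\notin F$.
\begin{enumerate}
\item There are $C,R>0$ such that for all $\xi\in\HH_E$,
\[
\sup_k\sum_{g\in S_k}|\PP\xi(g)|^2\le C\|\xi\|^2,\qquad
\liminf_{k\to\infty}\sum_{k\le|g|<k+R}|\PP\xi(g)|^2\ge C^{-1}\|\xi\|^2 .
\]
\item Let $\rho$ be an irreducible summand of $\pi_E$. Its tame vectors are dense,
and there are numbers $d_k\asymp k$ such that for all $\xi,\xi'$ and all tame $\zeta,\zeta'$,
\[
\lim_{k\to\infty}\frac1{d_k}\sum_{|g|\le k}\langle\xi,\rho(g)\zeta\rangle
\overline{\langle\xi',\rho(g)\zeta'\rangle}=\langle\xi,\xi'\rangle\overline{\langle\zeta,\zeta'\rangle}.
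\]
\end{enumerate}
\end{theorem}

\subsubsection{Boundary representations}
A \emph{boundary structure} on a unitary representation of $\Gamma$ is a unital
covariant representation of $C(\partial\Gamma)$ on the same Hilbert space.

\begin{theorem}\label{boundary}
For $E\notin F$, the representation $\pi_E$ carries two boundary structures $M^+$
and $M^-$. The operators $M^+(f)-M^-(f)$ are compact, and their common kernel is zero.
For almost every $E$, all the $M^\pm(f)$ belong to $\pi_E(\Gamma)''$, so that each
irreducible summand of $\pi_E$ inherits two distinct boundary structures.
\end{theorem}

The two structures play the part of the principal series with opposite
parameters that are identified by the Knapp--Stein operator. For free groups
this phenomenon was studied by Kuhn and Steger \cite{KS}.

\subsection{Organization of the paper}
Section \ref{sec2} fixes notation. Section \ref{sec3} estimates the error made by
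cutting a function along shadows and proves a vanishing criterion. Section
\ref{sec4} shows that kernel projections have coefficients in $\A$. It starts from
two ideas of Bunina, Miasnikov and Muliarchyk \cite{BMM}, which we reprove in the
form needed (Lemmas \ref{rapid} and \ref{john}). Section \ref{sec5} deduces a
factorization theory modeled on Cohn's theory for free algebras \cite{Co}.
Section \ref{sec6} continues the Green function across the real axis. There we
minimize a norm on an orbit, as Kempf and Ness do \cite{KN}, and then cut
geodesics in the middle, as in Ancona's theory. Section \ref{sec7} proves the
decay estimates, which are of Agmon--H\"ormander type \cite{AH}. The main theorems
are proved in Section \ref{sec8}, and Section \ref{sec9} translates them into a
statement about group von Neumann algebras.

\section{Preliminaries}\label{sec2}

\subsection{Hyperbolic groups and shadows}
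Put $d(x,y)=|x^{-1}y|$ and $(x,y)_p=\frac12(d(x,p)+d(y,p)-d(x,y))$, and let $B_k$ be
the ball of radius $k$. Fix $\delta$ with
$(x,z)_p\ge\min\{(x,y)_p,(y,z)_p\}-\delta$. For some $\epsilon>0$ there is a metric
$\sigma$ on $\Gamma$ such that
\begin{equation}\label{visual}
\tfrac12e^{-\epsilon(x,y)_e}\le\sigma(x,y)\le e^{-\epsilon(x,y)_e}\qquad(x\ne y);
\end{equation}
this is the chain construction of \cite[Chapitre 7]{GH}. The \emph{shadow} of $p$ is
$O_L(p)=\{y:(e,y)_p\le L\}$. If the shadows of $p,p'\in S_k$ meet, then
$d(p,p')\le2L+2\delta$. So the shadows of the points of a sphere have
\emph{bounded overlap}, uniformly in the radius.

\subsection{Matrices and property RD}
A \emph{matrix} is a function $b$ from $\Gamma$ to the Hilbert--Schmidt scalar
matrices of a given finite or countable size, and $|b(g)|$ is the
Hilbert--Schmidt norm. Products are convolutions, $b^*(g)=b(g^{-1})^*$ and
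$\tau(b)=\operatorname{Tr}b(e)$. The pointwise product with a scalar function $f$ is
written $f\cdot b$. Matrices act on \emph{rows} from the right, and $\|b\|_{op}$ is the
norm of this action on $\ell^2$. For real $t,d$, the spaces $A_t$ and $H^d$ are
defined, in every size, by the norms
\[
\|b\|_t^2=\sum_ge^{2t|g|}|b(g)|^2,\qquad\|b\|_{H^d}^2=\sum_g(1+|g|)^{2d}|b(g)|^2 .
\]
Thus $A_0=\ell^2$ and $\A=\bigcup_{t>0}A_t$. We write $\|b\|_{t,p}$ when $|g|$ is replaced by
$d(p,g)$. A matrix is \emph{tempered} if it lies in some $H^d$, and
\emph{rapidly decaying} if it lies in all of them.

Property RD \cite{Haa,Jo,dlH} is used in its spherical form (see
\cite[Lemma 3.1]{BMM}):
\begin{equation}\label{RD}
\|bc\|_0\le C(1+k)\|b\|_0\|c\|_0\quad\text{if $b$ or $c$ is supported on }S_k .
\end{equation}
By duality, the same bound holds for $\|\one_{S_k}\cdot(bc)\|_0$ with $b,c$ arbitrary.
We use the following standard consequences freely. We have
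$\|b\|_{op}\le C\|b\|_{H^2}$ and $\|bc\|_{H^{-2}}\le C\|b\|_0\|c\|_0$. For $d\ge2$, $H^{-d}$ is a
bimodule over the algebra $H^d$. For $|r|<t$, multiplication by $A_t$ is bounded on
$A_r$, on either side. Finally, the square matrices in $\C1+\A$ are stable under
holomorphic functional calculus. Indeed, conjugating $b\in\A$ by
$e^{r\min(|\cdot|,k)}$ changes it by $O(r)$ in operator norm, uniformly in $k$, so its
resolvents are bounded on $A_r$ for small $r$.

The \emph{range projection} $P_T$ of a bounded matrix $T$ is the orthogonal
projection such that $\xi P_T=0$ if and only if $\xi T=0$. Then $P_TT=T$, the
projection $P_{T^*}$ has image $\overline{\ell^2T}$, and
$\|P_T\|_0^2=\tau(P_T)=\tau(P_{T^*})$.

\begin{lemma}\label{solution}
Let $T\in\A$ have finitely many rows and let $q$ be a rapidly decaying projection.
If $T$ is not bounded below on $\ell^2q$, there is a tempered row
$\varphi=\varphi q\ne0$ with $\varphi T=0$.
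\end{lemma}
\begin{proof}
Take unit rows $\xi_j=\xi_jq$ with $\xi_jT\to0$. The matrices $\xi_j^*\xi_j$ are bounded in
$H^{-2}$ and have trace $1$. Take a nonzero row of a weak limit.
\end{proof}

\begin{lemma}\label{HS}
Suppose that $(x,y)_e\le L$ for all $x\in X$, $y\in Y$. Then for $t\in\R$,
\[
\sum_{x\in X\cap S_k}\sum_{y\in Y}e^{2t|y|}\big(|b(x^{-1}y)|^2+|b(y^{-1}x)|^2\big)
\le C_{L,t}\,e^{-2tk}\|b\|_t^2 .
\]
\end{lemma}
\begin{proof}
If $g=x^{-1}y$, then $0\le|y|-|g|+k\le2L$ and $g\in O_L(x^{-1})$. By bounded overlap,
each $g$ occurs boundedly often.
\end{proof}

\section{Cutoffs and currents}\label{sec3}

From now on the letter $t$ denotes an exponent in $(0,\epsilon/2]$.

\subsection{Cutoffs}
A function $f:\Gamma\to[0,1]$ is \emph{H\"older} if
$|f(w)-f(y)|\le Le^{-\epsilon(w,y)_p}$ for some $L,p$ and all $w,y$. If it is moreover
supported in $O_L(p)$, it is an \emph{$L$-cutoff at $p$}.

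Fix an integer $L_0$ with $e^{-\epsilon L_0}\le2^{-8}$. For $s\in S_{L_0}$ and $1\le j\le6$ put
$Z_j^s=\{y:\sigma(s,y)\ge2^{-j}\}$. By \eqref{visual}, Lemma \ref{HS} applies to
$Z_j^s$ and the complement of $Z_{j+1}^s$. For $j\le5$ let $\theta_j^s:\Gamma\to[0,1]$ be
Lipschitz for $\sigma$, equal to $1$ on $Z_j^s$ and to $0$ outside $Z_{j+1}^s$.

If $|p|\ge L_0$, choose $s\in S_{L_0}$ on a geodesic from $e$ to $p^{-1}$, call it the
\emph{type} of $p$, and put $f_{p,j}(y)=\theta^s_j(p^{-1}y)$. Since
$\sigma(s,p^{-1})\le2^{-8}$, these functions vanish at $e$ and are $L$-cutoffs at $p$,
with $L$ independent of $p$. If $p$ lies on a geodesic from $e$ to $g$, then
$(s,p^{-1}g)_e=0$, so
\begin{equation}\label{ongeodesic}
p^{-1}g\in Z_1^s\quad\text{and}\quad f_{p,j}(g)=1 .
\end{equation}

\subsection{Currents}
The \emph{current} of $u$ through $f$, relative to $b$, is
\[
J_f(u,b)=(f\cdot u)b-f\cdot(ub),\qquad
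J_f(u,b)(y)=\sum_w(f(w)-f(y))\,u(w)b(w^{-1}y).
\]
Put $W_k(u)=\sum_we^{-t||w|-k|}|u(w)|^2$.

\begin{lemma}\label{current}
Let $b\in A_t$.
\begin{enumerate}
\item If $f$ is H\"older with constant $L$ at $e$ and $u$ is supported on $S_m$, then
$\|J_f(u,b)\|_t\le CL(1+m)e^{-tm}\|u\|_0\|b\|_t$. Hence
$\|J_f(u,b)\|_t\le CL\|u\|_{-t/2}\|b\|_t$ for all $u$.
\item If $f_p$ is an $L$-cutoff at $p$ for each $p\in S_k$, then
\[
\sum_p\|J_{f_p}(u,b)\|_{t,p}^2\le C_L\|b\|_t^2\,W_k(u),\qquad
\sum_p\|f_p\cdot b\|_{t,p}^2\le C_Le^{-2tk}\|b\|_t^2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
As $2t\le\epsilon$, we have $e^{t|y|}|f(w)-f(y)|\le Le^{td(w,y)-t|w|}$. So (1) follows from
\eqref{RD}.

For (2), let $L'=L+\delta$ and split $u$ along $O_{L'}(p)$. By (1), translated to $p$, the
inner part contributes at most
$C\|b\|_t^2\sum_{w\in O_{L'}(p)}e^{-td(p,w)}|u(w)|^2$. By bounded overlap the sum over
$p$ is at most $C\|b\|_t^2W_k(u)$.

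For the outer part, $w\notin O_{L'}(p)$ and only $y\in O_L(p)$ matters. Hyperbolicity
gives $(w,y)_p\le L'$, so $d(p,y)\le d(w,y)-d(w,p)+2L'$. By Minkowski's inequality the
norm of this part is at most
\[
C\sum_w|u(w)|e^{-td(w,p)}\beta(w^{-1}p),\qquad
\beta(x)^2=\sum_{g\in O_{L'}(x)}e^{2t|g|}|b(g)|^2 .
\]
The $\ell^2$-norm of $\beta$ on each sphere is at most $C\|b\|_t$, so
$\|e^{-t|\cdot|/2}\cdot\beta\|_{op}\le C\|b\|_t$. As $d(w,p)\ge||w|-k|$, the first bound
follows. The second holds because $d(p,y)\le|y|-k+2L$ on $O_L(p)$.
\end{proof}

\subsection{A vanishing criterion}
For a matrix $T$ with $m<\infty$ rows, $\A T$ denotes the left module of rows
$\{\xi T:\xi\in\A^m\}$.

\begin{defi}
A matrix $T\in A_t$ with $m<\infty$ rows is \emph{closed} if $\N=\A T\cap A_t$ is closed in
$A_t$, and there is $\Pi\in M_m(\A)$ such that $\Pi T=T$ and $\xi\Pi=0$ whenever $\xi\in\A^m$
and $\xi T=0$.
\end{defi}

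For such a matrix, $\Lambda(\xi T)=\xi\Pi$ defines a map on $\N$ which commutes with
translations. Moreover,
\begin{equation}\label{baire}
\Lambda:\N\to A_\kappa\ \text{ is bounded for some }\kappa>0 .
\end{equation}
Indeed, $\Lambda c$ is characterized by $(\Lambda c)T=c$ and $(\Lambda c)\Pi=\Lambda c$. So the sets
$\{c:\|\Lambda c\|_{1/j}\le j\}$ are closed by weak compactness, and Baire's theorem
applies.

\begin{prop}\label{vanish}
Let $T$ be closed and let $\varphi$ be a tempered row with $\varphi T=0$. If
$J_f(\varphi,T)\in\A T$ for every H\"older function $f$, then $\varphi\Pi=0$.
\end{prop}
\begin{proof}
The hypothesis is translation invariant, so it suffices to show that
$(\varphi\Pi)(e)=0$. We may assume $\Pi\in A_\kappa$. Extend $\Lambda$ to $A_t$ by orthogonal
projection. The map $c\mapsto(\Lambda c)(e)$ is bounded, so by equivariance there is a
matrix $h\in A_{-t}$ with $\Lambda c=ch$ for $c\in\N$.

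\textbf{Step 1: an almost Hilbert--Schmidt operator.}
Fix a type $s$, drop it from the notation, and put $\theta=\theta_5$. Let $\mathcal V$
be the Hilbert space of rows $u\in A_{-t/2}$ supported in $Z_2$ with $c=uT\in\N$, with
squared norm $\|u\|_{-t/2}^2+\|c\|_t^2$. Put $\xi=\Lambda c$ and
\[
Yu=((1-\theta)\cdot\xi)T=(1-\theta)\cdot c-J_\theta(\one_{Z_4}\cdot\xi,T)
-\sum_mJ_\theta(\one_{S_m\setminus Z_4}\cdot\xi,T)\in\N .
\]
We claim that for each $M\ge1$, the operator $Y:\mathcal V\to A_t$ is a sum $Y_M+Y_M'$ with
\begin{equation}\label{YM}
\|Y_M\|_{HS}\le CM^3,\qquad\|Y_M'\|\le Ce^{-tM/2}.
\end{equation}
Write $c=c'+c''$, where $c'=\one_{Z_3}\cdot c$. By Lemma \ref{HS}, $u\mapsto c''$ is
Hilbert--Schmidt. Hence so is the first term, which is $(1-\theta)\cdot c''$. The second term is
$(1-\theta)\cdot((\one_{Z_4}\cdot\xi)T)$. It is supported outside $Z_5$, so it is Hilbert--Schmidt
by the same lemma.

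Next, $\xi=c'h+c''h$. The map $c'\mapsto\one_{S_m\setminus Z_4}\cdot(c'h)\in\ell^2$ has
Hilbert--Schmidt norm at most $Ce^{tm}$, by Lemma \ref{HS} with exponent $-t$. The
map $c''\mapsto\one_{S_m}\cdot(c''h)$ has norm at most $C(1+m)e^{tm}$, by \eqref{RD}. By
Lemma \ref{current}(1), the $m$-th term of the sum therefore has Hilbert--Schmidt
norm at most $C(1+m)^2$. Since $\|\xi\|_0\le C\|c\|_t$, it also has norm at most
$C(1+m)e^{-tm}$. Splitting the sum at $m=M$ proves \eqref{YM}.

\textbf{Step 2: summation over a sphere.}
Order $S_k$, for $k$ large, and put $f_p=f_{p,1}\prod_{q<p}(1-f_{q,1})$. Only boundedly
many $q$, at bounded distance from $p$, matter in this product. So the $f_p$ are
cutoffs with a uniform constant. The function $\chi_k=1-\sum_pf_p$ vanishes
outside $B_k$ and tends to $1$ pointwise. Put $c_p=(f_p\cdot\varphi)T\in\N$ and
$\xi_p=\Lambda c_p$. Then $\sum_pc_p=-(\chi_k\cdot\varphi)T$, so
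\[
\sum_{p\in S_k}\xi_p(e)=-((\chi_k\cdot\varphi)\Pi)(e)\longrightarrow-(\varphi\Pi)(e).
\]
Let $u_p$ be the translate of $f_p\cdot\varphi$ by $p^{-1}$. It lies in the space
$\mathcal V$ of the type of $p$. By Lemma \ref{current}(2),
$\sum_p\|u_p\|_{\mathcal V}^2\le CW_k(\varphi)\le Ck^{2D}$ for some $D$. As $\xi_p=\xi_p\Pi$,
\[
\xi_p(e)=((f_{p,5}\cdot\xi_p)\Pi)(e)+(\Lambda Yu_p)(p^{-1}).
\]
The row $\sum_pf_{p,5}\cdot\xi_p$ has $\ell^2$-norm $O(k^D)$ by bounded overlap, and it
vanishes on $B_{k-L-1}$. So the first terms add up to $O(k^De^{-\kappa k})$. In the second
terms the points $p^{-1}\in S_k$ are distinct and there are finitely many types. By the
Cauchy--Schwarz inequality, \eqref{baire} and \eqref{YM}, they add up to at most
\[
Ck^D\big(M^3e^{-\kappa k}+|S_k|^{1/2}e^{-tM/2}\big).
\]
With $M=k^2$, both bounds tend to $0$.
\end{proof}

\section{Kernel projections}\label{sec4}

\begin{theorem}\label{kernel}
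If $B\in\A$ has finitely many rows, then $P_{B^*}\in\A$.
\end{theorem}

It is shown in \cite[Theorem B]{BMM} that such projections are equivalent to
projections over $C^*_r(\Gamma)$. We need the projection itself.

\subsection{A weighted lower bound}
We consider matrices $T\in A_t$ such that $P=P_T$ has finite trace and
\begin{equation}\label{lower}
\|\xi P\|_0\le C\|\xi T\|_t\qquad\text{for all rows }\xi\in\ell^2 .
\end{equation}
By translation, $\|\cdot\|_t$ may be replaced here by any $\|\cdot\|_{t,p}$.

\begin{lemma}\label{rapid}
If \eqref{lower} holds, then $P$ is rapidly decaying.
\end{lemma}
\begin{proof}
We have $(f\cdot P)T=J_f(P,T)+f\cdot T$. So for any cutoffs $f_p$ at the points of $S_k$,
\begin{equation}\label{PfP}
\sum_p\|(f_p\cdot P)P\|_0^2\le C(W_k(P)+e^{-2tk}).
\end{equation}
Let $g$ be long, let $p$ lie in the middle third of a geodesic from $e$ to $g$, and let
$f=f_{p,2}$. Put $\tilde f(y)=1-f(gy)$. From $P=P^2=P^*$ we get
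\[
P(g)=((f\cdot P)P)(g)+((\tilde f\cdot P)P)(g^{-1})^* .
\]
By \eqref{ongeodesic}, $\tilde f$ is a cutoff at $g^{-1}p$. It depends only on
$g^{-1}p$ and on the type of $p$. There are about $|g|/3$ choices of $p$. Summing over
them and using \eqref{PfP}, we obtain for each integer $j\ge0$
\[
\sum_g|g|^{j+1}|P(g)|^2\le C_j+C_j\sum_kk^j(W_k(P)+e^{-2tk})
\le C_j'+C_j'\sum_g|g|^j|P(g)|^2 .
\]
Since $P\in\ell^2$, the lemma follows by induction on $j$.
\end{proof}

\begin{lemma}\label{division}
Assume \eqref{lower}, and let $q\in\A$ be a projection with $\|q-P\|_{op}\le\frac12$. If
$\xi=\xi q\in\ell^2$ and $\xi T\in A_t$, then $\xi\in\A$.
\end{lemma}
\begin{proof}
Every row $u$ satisfies $\|u\|_0\le2\|uP\|_0+2\|u(1-q)\|_0$. For $u=f\cdot\xi$ we have
$u(1-q)=-J_f(\xi,q)$ and $uT=J_f(\xi,T)+f\cdot(\xi T)$. Take $f=f_{p,1}$ and sum over
$p\in S_k$. With $x_m=\|\one_{S_m}\cdot\xi\|_0^2$, Lemma \ref{current} gives, for some $r>0$,
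\[
\sum_{m\ge k}x_m\le C\sum_me^{-r|m-k|}x_m+Ce^{-rk}\qquad(k\ge L_0).
\]
Multiply by $w_k=e^{\min(k,M)/K}$, where $K\ge2/r$ is an integer, and sum over $k$. This gives
$\frac K3\sum_{m\ge L_0+K}w_mx_m\le C'(1+\sum_mw_mx_m)$, with $C'$ independent of $K$
and $M$. Take $K\ge6C'$, absorb the last sum, and let $M\to\infty$.
\end{proof}

\subsection{An extremal matrix}
Let $B\in A_t$ have $l<\infty$ rows. Put $Q=P_{B^*}$ and $\N=\ell^2Q\cap A_t$. This is a
closed subspace of $A_t$, and $\tau(Q)\le l$.

\begin{lemma}\label{john}
There is a matrix $T$ with finitely many rows, all in $\N$, which satisfies
\eqref{lower} and $\N\subset\ell^2T$.
\end{lemma}
\begin{proof}
As $Q\in\ell^2$, each map $u\mapsto u(g)=(uQ)(g)$ is compact on $\N$. Hence the inclusion
$\N\to H^2$ is compact. Let $\mathcal C$ be the set of all $T^*T$, where $T$ has countably
many rows $u_i\in\N$ and $\|T\|_t\le1$. The operator $T^*T=\sum u_i^*u_i$ is a linear function
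of the positive operator $\sum\langle\cdot,u_i\rangle u_i$ on $\N$, whose trace is at most $1$. By
compactness of the inclusion, this function is weak-$*$ to norm continuous. So $\mathcal C$ is
convex and norm compact.

Let $X_\eta$ maximize $\tau(\log(1+X/\eta))$ on $\mathcal C$. Differentiating toward
$X'\in\mathcal C$ gives
\[
\tau((X_\eta+\eta')^{-1}X')\le\tau((X_\eta+\eta)^{-1}X')\le\tau((X_\eta+\eta)^{-1}X_\eta)\le l
\qquad(\eta'\ge\eta).
\]
Let $T^*T$ be a limit point of $X_\eta$ as $\eta\to0$. Taking $X'=u^*u/\|u\|_t^2$, we get
\begin{equation}\label{var}
\tau(u(T^*T+\eta)^{-1}u^*)\le C\|u\|_t^2\qquad(u\in\N,\ \eta>0).
\end{equation}
A weak limit $\xi$ of $u(T^*T+\eta)^{-1}T^*$ then satisfies $\xi=\xi P_T$, $\xi T=u$ and
$\|\xi\|_0^2\le C\|u\|_t^2$. So \eqref{var} implies \eqref{lower} and $\N\subset\ell^2T$.

Let $1_m$ be the projection on the first $m$ indices. By Lemma \ref{rapid},
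$\|(1-1_m)P_T\|_{op}\to0$. Thus $T^*1_mT\ge\frac12T^*T$ for large $m$, and \eqref{var} persists
when $T$ is replaced by its first $m$ rows.
\end{proof}

\subsection{Proof of Theorem \ref{kernel}}
Take $T$ as in Lemma \ref{john}, so that $P_{T^*}=Q$. By Lemma \ref{rapid} and functional
calculus, there is a projection $q\in\A$ within $\frac12$ of $P=P_T$. Then $P$ maps $\ell^2q$
bijectively onto $\ell^2P$. So each $c\in\N$ is $\xi T$ for a unique $\xi\in\ell^2q$, and
$\xi\in\A$ by Lemma \ref{division}. Applied to the rows of $T$, this gives $\Pi=\Pi q\in\A$
with $\Pi T=T$. Hence $T$ is closed, $\A T\cap A_t=\N$ and $\Pi P=P$. Proposition
\ref{vanish} now reads:
\begin{itemize}
\item[$(*)$] a tempered row $\varphi=\varphi P$ with $\varphi T=0$, all of whose currents
$J_f(\varphi,T)$ lie in $\ell^2Q$, is zero.
\end{itemize}

Put $R_\eta=P(TT^*+\eta)^{-1}$, and suppose that $\tau(R_\eta)\to\infty$ as $\eta\to0$. The
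positive matrices $\varphi_\eta=R_\eta/\tau(R_\eta)$ are bounded in $H^{-2}$, and
$\|\varphi_\eta T\|_0^2\le1/\tau(R_\eta)$. A limit point $\varphi$ satisfies $\tau(\varphi)=1$,
$\varphi P=\varphi$ and $\varphi T=0$. Moreover $J_f(\varphi,T)=\lim(f\cdot\varphi_\eta)T$ in $\ell^2$. This
contradicts $(*)$, so $\tau(R_\eta)$ is bounded. If $u=\xi T^*\in A_t$, we deduce
\[
\|\xi Q\|_0^2=\lim_{\eta\to0}\tau(uR_\eta u^*)\le C\|u\|_{op}^2\le C'\|u\|_t^2 .
\]
Thus $T^*$ satisfies \eqref{lower}, and $Q$ is rapidly decaying by Lemma \ref{rapid}.

Now, for any tempered $\varphi$ with $\varphi T=0$, the current $(f\cdot\varphi)T$ is fixed by $Q$,
by associativity. By $(*)$ and Lemma \ref{solution}, $T$ is bounded below on $\ell^2P$. So
$Q$ is a holomorphic function of $T^*T$ vanishing at $0$, and $Q\in\A$.\qed

\section{Factorization}\label{sec5}

\subsection{Full matrices}
In this section and the next, a finite matrix $B$ over $\A$ comes with projections
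$q',q\in\A$ such that $B=q'Bq$. It is viewed as a map $\ell^2q'\to\ell^2q$, and the symbol $1$
stands for the relevant projection. We call $B$ \emph{full} if this map is injective with
dense range. Then $\tau(q')=\tau(q)$, and $B$ has an inverse among the operators
affiliated with the group von Neumann algebra. ``Invertible'' means invertible over
$\A$, or equivalently as a bounded operator. By Lemma \ref{solution}, a full
non-invertible matrix kills a nonzero tempered row and a nonzero tempered column.

\begin{lemma}\label{modules}
\begin{enumerate}
\item A submodule of $\A^l$ generated by a subset of $A_t$ is generated by a finite part
of that subset.
\item If $B$ is full, every finitely generated module between $\A B$ and $\A q$ is
$\A T$ for a factorization $B=vT$ into full matrices. It equals $\A B$ if and only if $v$
is invertible, and it equals $\A q$ if and only if $T$ is invertible.
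\item If $B$ is full, $\xi\in\ell^2$ and $\xi B\in\A$, then $\xi B\in\A B$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Otherwise there is a matrix $T\in A_t$ with infinitely many rows, none of which lies
in the module generated by the previous ones. By Theorem \ref{kernel}, $P=P_T\in\A$.
For large $m$ we have $\|P(1-1_m)P\|_{op}<1$, and then
$T=(1-P(1-1_m)P)^{-1}P\,1_mT$. This is a contradiction.

(2) Let the rows of $T$ be generators, and give $T$ the projections $P_T,q$. Then $T$ is
full and $B=vT$ with $v=q'vP_T$. As $v$ is injective and $\tau(q')=\tau(P_T)$, it is full.
A full matrix with a one-sided inverse is invertible, which gives the last assertions.

(3) Apply (2) to the module generated by $B$ and $\xi B$. Then $T=XB+Y\xi B$ with
$X,Y\in\A$, so $v^{-1}=(X+Y\xi)q'\in\ell^2$. It follows that $v$ satisfies \eqref{lower}. Lemma
\ref{division} shows that $v^{-1}\in\A$.
\end{proof}

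A full non-invertible matrix $v$ is \emph{irreducible} if it is not a product of two
full non-invertible matrices. Then $v^*$ is irreducible, and
$\operatorname{coker}v=\A q/\A v$ is a simple module. In particular $\A v$ is the annihilator
of a nonzero tempered column, so $v$ is closed, with $\Pi=1$.

\begin{prop}\label{length}
Every full non-invertible matrix is a product of irreducible ones.
\end{prop}
\begin{proof}
Let $B\in A_t$. We use the following remark twice. If $T_0=wT\in A_t$ with $w,T\in\A$, and if
$\varphi$ is tempered with $\varphi w=0$, then
\begin{equation}\label{passing}
J_f(\varphi,T_0)=J_f(\varphi,w)T\in\A T\cap A_t .
\end{equation}

By Lemma \ref{modules}(1), among the proper submodules containing $\A B$ and generated by
rows in $A_t$ there is a maximal one, $\A T_0$, with $T_0\in A_t$ full. Let $\psi\ne0$ be a
tempered column with $T_0\psi=0$. By maximality, $\A T_0\cap A_t$ is the annihilator of $\psi$
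in $A_t\cap\A q$, so $T_0$ is closed. Suppose that $T_0=wT$ with $w,T$ full and
non-invertible, and choose $\varphi\ne0$ with $\varphi w=0$. By \eqref{passing} and maximality,
all currents of $\varphi$ lie in $\A T_0$, contradicting Proposition \ref{vanish}. So $T_0$ is
irreducible. Thus every full non-invertible matrix has an irreducible right factor and,
by taking adjoints, an irreducible left factor.

Write $B=v_1\cdots v_jT_j$ with irreducible $v_i$, and continue as long as $T_j$ is not
invertible. The modules $\A T_j$ increase strictly. By Lemma \ref{modules}(1), it suffices to
show that each is generated by rows in $A_t$. Suppose that the module preceding $\A T_j$ is
$\A T'$, with $T'\in A_t$ full. Then $T'=wT_j$ with $w$ irreducible. Take $\varphi\ne0$ with
$\varphi w=0$. By Proposition \ref{vanish}, some $J_f(\varphi,w)$ is not in $\A w$. By simplicity,
$\A T_j$ is generated by $T'$ and $J_f(\varphi,w)T_j$, and this row is in $A_t$ by \eqref{passing}.
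\end{proof}

\begin{lemma}\label{schur}
Let $v,v'$ be irreducible and let $vX=Yv'$ with $X,Y\in\A$. If the cokernels of $v$ and $v'$ are
not isomorphic, then $X=Zv'$ for some $Z\in\A$. If $v=v'$, then $X=\mu+Zv$ with $\mu\in\C$.
\end{lemma}
\begin{proof}
The matrix $X$ induces a map between the two simple cokernels, which gives the first
claim. If the second fails, $X-\mu$ induces an automorphism for every $\mu$. So there is
$X_\mu$, unique modulo $\A v$, with $X_\mu(X-\mu)\equiv1$. Near $\mu_0$ we can take
$X_\mu=(1-(\mu-\mu_0)X_{\mu_0})^{-1}X_{\mu_0}$, and near infinity $X_\mu=(X-\mu)^{-1}$. If $\psi\ne0$ is
tempered and $v\psi=0$, then $\mu\mapsto X_\mu\psi$ is entire, nonzero and tends to $0$ at
infinity. This contradicts Liouville's theorem.
\end{proof}

\subsection{A normal form}
Fix irreducible matrices $v_1,\dots,v_l$ with pairwise non-isomorphic cokernels. In the
appropriate spaces of matrices over $\A$, fix linear complements of
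\[
\{v_iX+Zv_j\},\qquad\{Zv_j\},\qquad\{v_iX\},
\]
and call their elements \emph{reduced}. A \emph{datum} is a graded finite-dimensional
space $V=\bigoplus V_i$, together with a triple $\mathsf d=(N,C,R)$ of block matrices indexed by
a homogeneous basis of $V$. Here $N$ is square, $R$ is a block row and $C$ is a block column. Their
blocks lie in the first, second and third complements respectively. We require $N$ to be
strictly upper triangular in some homogeneous basis, and we put
\[
\tB=\bigoplus_i1_{V_i}\otimes v_i+N .
\]
This matrix is full. The adjoints $(N^*,R^*,C^*)$ form a datum for the $v_i^*$. If
$W\subset V$ is graded and $N$-invariant, $\tB_W$ denotes the restriction of $\tB$ to $W$.

\begin{lemma}\label{constant}
Let $\psi$ be a column, with entries in any left $\A$-module, such that $\tB\psi=0$ and
$R\psi=0$. Let $W\subset V$ be the smallest graded subspace in which $\psi$ takes its values.
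Then $W$ is $N$-invariant and $R|_W=0$. A row $r$ kills $\psi$ if and only if
$r|_W\in\A\tB_W$.
\end{lemma}
\begin{proof}
Choose a triangularizing homogeneous basis of $V$ which contains a basis of $W$, and for now
let $\tB_W$ be the corresponding submatrix. Let $\psi_1,\dots,\psi_m$ be the blocks of $\psi$ along
$W$. Those of a given degree are linearly independent over $\C$, and $\tB_W\psi=0$.

We prove by induction on $m$ that the rows of $\tB_W$ generate all relations among the
$\psi_\beta$. Let $(v,N_1)$ be the first block row of $\tB_W$, let $B'$ be the remaining square
block, and let $\psi'=(\psi_\beta)_{\beta\ge2}$. It is enough to show that the first block of every
relation lies in $\A v$. If not, simplicity gives $\psi_1=X\psi'$. Then $(vX+N_1)\psi'=0$, so by
induction
\[
vX+N_1=ZB'.
\]
Let $\beta$ be the first index with $X_\beta\ne0$, and let $v'$ be the diagonal block there. Since
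$N_1$ is reduced, the blocks of $N_1$ and $Z$ before $\beta$ vanish one after the other, and then
$vX_\beta=Z_\beta v'$. By Lemma \ref{schur}, $X_\beta=\mu+Yv'$, where $\mu=0$ unless $v'=v$. Replace
$\psi_1$ by $\psi_1-\mu\psi_\beta$, which is a change of basis preserving our hypotheses. Subtract from
$X$ the product of $Y$ with the block row $\beta$ of $B'$. We now have $\psi_1=X\psi'$ with
$X_{\beta'}=0$ for all $\beta'\le\beta$. After finitely many steps $\psi_1=0$, which contradicts linear
independence.

Finally, a product $Z\tB_W$ whose blocks are reduced is zero: look at the first nonzero block
of $Z$. Apply this to $R|_W$ and to the restrictions to $W$ of the other block rows of $\tB$.
\end{proof}

\begin{lemma}\label{realization}
Let $B$ be full and non-invertible. There are a datum and $D\in\A$ such that
$B^{-1}=D-R\tB^{-1}C$, and such that the matrices $(\tB\ \ C)$ and $(\tB^*\ \ R^*)$ are
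bounded below on $\ell^2$.
\end{lemma}
\begin{proof}
Factor $B$ by Proposition \ref{length}, and let the $v_i$ represent the cokernels of the
factors. If $X$ and $X'$ induce inverse isomorphisms between the cokernels of $v$ and $v_i$, then
$v_iX'=Y'v$ and $XX'=1+Zv$. So $v^{-1}=Xv_i^{-1}Y'-Z$. Multiplying these expressions gives
$B^{-1}=D-R\tB^{-1}C$, with $\tB$ upper triangular and with diagonal blocks among the $v_i$.

This Schur complement of $\left(\begin{smallmatrix}\tB&C\\R&D\end{smallmatrix}\right)$ is
unchanged by adding multiples of the rows or columns through $\tB$ to other rows or columns.
Such operations reduce the blocks of $N$, in order of increasing distance from the diagonal,
and then those of $R$ and $C$.

Now take such a representation with $\dim V$ minimal. If $(\tB^*\ \ R^*)$ is not bounded below,
Lemma \ref{solution} gives a column $\psi\ne0$ with $\tB\psi=0$ and $R\psi=0$. By Lemma
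\ref{constant} we can pass to $V/W$, contradicting minimality. The other case is adjoint to this
one.
\end{proof}

\section{The Green function on the real axis}\label{sec6}

\begin{theorem}\label{puiseux}
Let $E\in\R$ and $r>0$. There is an integer $m\ge1$ such that $s\mapsto G_{E+is^m}$, defined for
$s>0$, extends to a meromorphic function near $0$ with values in $A_{-r}$.
\end{theorem}

By Theorem \ref{kernel}, the kernel projection $p_E$ of $a-E$ lies in $\A$. It contributes
$p_E/(E-z)$ to $G_z$. Let $B$ be the restriction of $a-E$ to $1-p_E$. It is full and self-adjoint,
and we may assume that it is not invertible.

\subsection{Renormalization}
Take $(N,C,R)$ and $D$ from Lemma \ref{realization}. Give each $V_i$ an inner product. The
group $\mathsf G=\prod GL(V_i)$ acts by $h(N,C,R)=(hNh^{-1},hC,Rh^{-1})$. The orbits that we use lie in
a finite-dimensional representation $\mathcal D$ of $\mathsf G$, obtained by letting the blocks range over
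finite-dimensional spaces of reduced matrices. Give $\mathcal D$ a tensor product Hilbert norm.
For $y\in\R$ and $\mathsf d=(N,C,R)\in\mathcal D$ put
\[
\bB=\begin{pmatrix}\tB&C\\R&yD\end{pmatrix},\qquad
\bH(y,\mathsf d)=\begin{pmatrix}0&\bB\\\bB^*&0\end{pmatrix}+i\Omega .
\]
Thus $\bH$ has four block rows, and $\Omega$ is the projection on the second and fourth. Replacing
$\mathsf d$ by $h\mathsf d$ replaces $\bH$ by $\mathbf h\bH\mathbf h^*$, where
$\mathbf h=\operatorname{diag}(h,1,h^{*-1},1)$.

For $y>0$ let $\mathcal O_y$ be the orbit of $(N,\sqrt yC,\sqrt yR)$, formed from the original
datum. If $\mathsf d\in\mathcal O_y$, then $\bH$ is invertible. Indeed, an approximate null vector of $\bH$
or $\bH^*$ is almost killed by $\Omega$, as one sees by taking imaginary parts, and Lemma
\ref{realization} applies. Put $\bG=\bH^{-1}$. By Schur complement, $\Omega\bG\Omega$ is the inverse of
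$\left(\begin{smallmatrix}i&yB^{-1}\\yB^{-1}&i\end{smallmatrix}\right)$. Hence
$\bG_{22}+\bG_{24}=(i+yB^{-1})^{-1}$, that is,
\begin{equation}\label{recover}
(B-iy)^{-1}=y^{-1}(i+\bG_{22}+\bG_{24}).
\end{equation}

\begin{prop}\label{bounded}
There are $y_j\downarrow0$ and $\mathsf d_j\in\mathcal O_{y_j}$ such that $\mathsf d_j$ is bounded in
$\mathcal D$ and $\bG(y_j,\mathsf d_j)$ is bounded in $H^{-2}$.
\end{prop}
\begin{proof}
In this proof, the norm of a product involving $\bG$ is that of $H^{-2}$ unless indicated. Put
\[
\mu(y,\lambda)=\inf_{\mathsf d\in\mathcal O_y}\big(\|\mathsf d\|^2+\lambda^{-2}\|\bG(y,\mathsf d)\|^2\big).
\]
This is continuous in $\lambda>0$. As $N$ is strictly triangular, $\mu(y,\lambda)<1$ for fixed small $y$
and large $\lambda$. If the proposition fails, there are therefore $y_j\to0$ and $\lambda_j\to\infty$ with
$\mu(y_j,\lambda_j)=1$. Choose $\mathsf d_j$ attaining the infimum up to $o(1)$, and write $\bH_j,\bG_j$
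for the corresponding matrices. Take all limits along a free ultrafilter. The limit
$\mathsf d=(N,C,R)$ of $\mathsf d_j$ is a datum, by compactness of the flag variety. Put $\bH=\bH(0,\mathsf d)$.

\textbf{Step 1: the rows on which there is no blow-up.}
Let $\mathfrak a$ be the module of rows $u\in\A$ with $\|u\bG_j\|=o(\lambda_j)$. It is relatively closed
for the norm of $H^2$, and it contains the rows of $\bH$. From
$\bG_j^*-\bG_j=2i\bG_j\Omega\bG_j^*=2i\bG_j^*\Omega\bG_j$ we get
\[
\|u\bG_j\Omega\|_0^2=\|u\bG_j^*\Omega\|_0^2\le|\tau(u\bG_ju^*)| .
\]
So $\Omega\bG_j$ and $\bG_j\Omega$ are $O(\sqrt{\lambda_j})$. By the Cauchy--Schwarz inequality, it also
follows that $u\bG_j=o(\lambda_j)$ if and only if $u\bG_j^*=o(\lambda_j)$. With
$\varsigma=\operatorname{diag}(1,1,-1,-1)$ we have $\bG_j^*=-\varsigma\bG_j\varsigma$, so
$\mathfrak a\varsigma=\mathfrak a$. Thus $\mathfrak a$ contains the second and fourth blocks and is the sum of
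its intersections with the four blocks.

Apply Lemma \ref{constant} to the column formed by the classes modulo $\mathfrak a$ of the coordinate
rows of the third block. Do the same for the first block, with the adjoint datum. We obtain
graded subspaces $W,W'\subset V$ such that
\begin{equation}\label{flag}
W\text{ and }W'^\perp\text{ are $N$-invariant},\qquad R|_W=0,\qquad C^*|_{W'}=0 .
\end{equation}
A row $u$ of the third block is in $\mathfrak a$ if and only if $u|_W\in\A\tB_W$. In particular $\tB_W$
is closed. If $\varpi$ is the orthogonal projection on $W'\oplus0\oplus W\oplus0$, then
\begin{equation}\label{support}
\bG_j=\varpi\bG_j\varpi+o(\lambda_j).
\end{equation}

\textbf{Step 2: $W$ is orthogonal to $W'$.}
Suppose not, and let $\varpi'$ be the projection on $W\oplus0\oplus0\oplus0$. By minimality of $W'$, some
row of $\varpi'$ is not in $\mathfrak a$, so $\bG_j\varpi'\ne o(\lambda_j)$. By duality there are rows $u_j$,
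bounded in $H^2$, such that the weak limit $\varphi$ of $\varphi_j=u_j\bG_j/\lambda_j$ has
$(\varphi\varpi')(e)\ne0$. We have $\varphi\bH=0$ and $\varphi\Omega=0$. For H\"older $f$,
\[
J_f(\varphi_j,\bH_j)\bG_j=f\cdot\varphi_j-(f\cdot u_j)\bG_j/\lambda_j=O(1),
\]
and $J_f(\varphi_j,\bH_j)\to J_f(\varphi,\bH)$ in $H^2$ by Lemma \ref{current}. So
$J_f(\varphi,\bH)\in\mathfrak a$. Let $\varphi'\ne0$ be the restriction to $W$ of the first block of $\varphi$. Taking
third blocks and restricting to $W$, we find $\varphi'\tB_W=0$ and $J_f(\varphi',\tB_W)\in\A\tB_W$. This
contradicts Proposition \ref{vanish}.

\textbf{Step 3: conclusion.}
Let $h\in\mathsf G$ be $\frac12$ on $W$, $2$ on $W'$, and $1$ on $(W\oplus W')^\perp$. By \eqref{flag},
$\|h\mathsf d\|\le\|\mathsf d\|$. By \eqref{support},
$\bG(y_j,h\mathsf d_j)=\frac14\bG_j+o(\lambda_j)$. Minimality forces $\bG_j=o(\lambda_j)$. Then $\|\mathsf d\|=1$,
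and by minimality again $\|h\mathsf d\|\ge1$ for all $h\in\mathsf G$.

However, every homogeneous invariant polynomial of positive degree takes the same value at
$\mathsf d$ as at $(N_0,0,0)$, where $N_0$ is the original triangular part. This value is $0$. By
Hilbert's theorem on the null cone \cite{MFK}, the closure of the orbit of $\mathsf d$ contains $0$.
This is a contradiction.
\end{proof}

\subsection{A finite-dimensional reduction}
For $|g|\ge2L_0$, choose $p$ on a geodesic from $e$ to $g$ with $|p|=\lfloor|g|/2\rfloor$. For finite square
matrices $H\in A_t$, $X$ and $Y$, put
\[
\Psi_H(X,Y)(g)=\big(J_{f_{p,1}}(X,H)\,Y\big)(g).
\]
If $X=H^{-1}$, then $J_{f_{p,1}}(X,H)X=f_{p,1}\cdot X$. So by \eqref{ongeodesic},
\begin{equation}\label{recursion}
X(g)=\Psi_H(X,X)(g).
\end{equation}
Let $0<\alpha,\beta\le t/4$. Since $\|cY\|_{-\beta,p}\le C\|c\|_{t,p}\|Y\|_{-\beta}$, Lemma \ref{current} gives
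\[
\|\one_{S_k}\cdot\Psi_H(X,Y)\|_0^2\le Ce^{\beta k}\,W_{\lfloor k/2\rfloor}(X)\,\|H\|_t^2\|Y\|_{-\beta}^2 .
\]
Summing over $k$,
\begin{equation}\label{bilinear}
\|\Psi_H(X,Y)\|_{-(\alpha+\beta)/2}\le C\|H\|_t\|X\|_{-\alpha}\|Y\|_{-\beta}.
\end{equation}

\begin{lemma}\label{ift}
Let $H(\omega)\in A_t$ be real analytic in a finite-dimensional parameter. Let $X_0$ be tempered and satisfy
\eqref{recursion} for $H(\omega_0)$, and let $0<r'\le r\le t/4$. For every large $k$ there is a real
analytic map $\Phi$ from a neighborhood of $(\omega_0,X_0|_{B_k})$ to $A_{-r'}$ with these properties.
The matrix $\Phi(\omega,x)$ extends $x$ and satisfies \eqref{recursion} outside $B_k$. If $X$ satisfies
\eqref{recursion} outside $B_k$, and $(\omega,X)$ is close to $(\omega_0,X_0)$ for the norm of $A_{-r}$, then
$X=\Phi(\omega,X|_{B_k})$.
\end{lemma}
\begin{proof}
By \eqref{bilinear}, the derivative at $X_0$ of $X\mapsto\Psi_H(X,X)$ maps $A_{-\alpha}$ to
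$A_{-3\alpha/4}$ for $\alpha\in\{r,r'\}$. Restricted to the complement of $B_k$, it has norm
$O(e^{-\alpha k/4})$ on $A_{-\alpha}$. Apply the implicit function theorem in both spaces.
\end{proof}

\subsection{Proof of Theorem \ref{puiseux}}
We may decrease $r$. Extend $\bH$ and $\bG$ by the identity on the complement of their supporting
projection, so that they become ordinary square matrices. Pass to a subsequence in Proposition
\ref{bounded} along which $\omega_j=(y_j,\mathsf d_j)\to\omega_0$ and $\bG(\omega_j)\to X_0$ in $A_{-r}$. Then $X_0$ is
tempered and satisfies \eqref{recursion}. Take $\Phi$ from Lemma \ref{ift}. Near
$(\omega_0,X_0|_{B_k})$, consider the set
\[
\mathcal S=\{(y,\mathsf d,x):\ y>0,\ \mathsf d\in\mathcal O_y,\ \bH(y,\mathsf d)\Phi(y,\mathsf d,x)=1\}.
\]
The first two conditions are semialgebraic, and the last defines an analytic set. So $\mathcal S$ is
semianalytic.

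Let $\mathcal S'\subset\mathcal S$ be the subset where $\Phi=\bG$. It is closed in $\mathcal S$, and it is also open.
Indeed, near one of its points $\bH$ is invertible on $A_{-r'}$ for some small $r'$. Lemma \ref{ift},
applied at that point, shows that nearby values of $\Phi$ lie in $A_{-r'}$. They must then equal $\bG$.

Thus $\mathcal S'$ is a union of connected components of $\mathcal S$, so it is semianalytic \cite{BiM}. It
accumulates at $(\omega_0,X_0|_{B_k})$. The curve selection lemma \cite{Lo} gives a real analytic arc
$(y(s),\mathsf d(s),x(s))$ which starts at this point and lies in $\mathcal S'$ for $s>0$. Reparametrize it so
that $y(s)=s^m$. Along the arc $\bG=\Phi$ is analytic at $s=0$, and \eqref{recover} concludes the
proof.\qed

\section{Spherical functions and boundary representations}\label{sec7}

\subsection{Regular parameters}
Call $E\in\R$ \emph{regular} if $G_z$ extends holomorphically from the upper half-plane to a
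neighborhood of $E$, with values in $A_{-r}$. By Theorem \ref{puiseux} and the identity theorem, $G_z$ is
given on an upper half-disc about any real point $E$ by a convergent Laurent series in $(z-E)^{1/m}$.
Its coefficients are determined pointwise on $\Gamma$, so regularity does not depend on $r$. The series
also shows that the irregular points are isolated. They lie in the spectrum of $a$, so they form a
finite set $F$.

Fix $E\notin F$. Then $B=a-E$ is full, and we choose $t$ with $B\in A_t$. The limits $G^\pm=G_{E\pm i0}$ lie in
every $A_{-r}$. They are two-sided inverses of $B$, they are adjoint to each other, and
$2\pi i\phi_E=G^+-G^-$. The space $\HH_E$ is the separated completion of $\A^n$ for
\begin{equation}\label{inner}
\langle[u],[u']\rangle=\tau(u\phi_Eu'^*)=\lim_{\eta\downarrow0}\frac\eta\pi
\langle uG_{E\pm i\eta},u'G_{E\pm i\eta}\rangle_{\ell^2}.
\end{equation}
The group acts by left translations, and the $\zeta_i$ are the classes of the rows of the identity. By
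\eqref{inner}, $\pi_E$ is weakly contained in $\lambda_\Gamma$, and $\|[u]\|\le C\|u\|_{H^2}$. Since
$\langle\xi,[u]\rangle=\tau((\PP\xi)u^*)$, we get $\|\PP\xi\|_{H^{-2}}\le C\|\xi\|$. Also $\PP[u]=u\phi_E$ and $(\PP\xi)B=0$.

\begin{lemma}\label{injective}
For $u\in\A^n$, we have $[u]=0$ if and only if $u\in\A B$. In particular $B$ is closed.
\end{lemma}
\begin{proof}
Clearly $B\phi_E=0$. Conversely, let $[u]=0$. The function $\operatorname{Im}\tau(uG_{E+i\eta}u^*)$ is smooth at
$\eta=0$ and vanishes there. It equals $\eta\|uG_{E+i\eta}\|_0^2$. Hence $uG^+\in\ell^2$, and Lemma
\ref{modules}(3) applies.
\end{proof}

\begin{lemma}\label{ehrling}
For every $\varepsilon>0$ there are $K\ge1$ and $C$ such that for all rows $c\in A_t$,
\[
\|\one_{S_K}\cdot(cG^\pm)\|_0\le\varepsilon\|c\|_t+C\|[c]\| .
\]
\end{lemma}
\begin{proof}
If $[c]=0$, then $cG^\pm=\Lambda c$. By \eqref{baire} we can choose $K$ such that the left side is at most
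$\frac\varepsilon2\|c\|_t$ for all such $c$. If no $C$ works, there are unit rows $c_j\in A_t$ with $[c_j]\to0$ for which
the left side exceeds $\varepsilon$. A subsequence converges in $A_{t/2}$, and its limit contradicts the choice of
$K$.
\end{proof}

\subsection{Two boundary structures}
For H\"older $f$ and $u\in\A^n$, put
\[
c_z=(f\cdot(uG_z))(a-z)=J_f(uG_z,a)+f\cdot u .
\]
As $z\to E\pm i0$, it converges in $H^2$ to a row $c^\pm\in\A^n$, and
\begin{equation}\label{cut}
c_zG_z=f\cdot(uG_z),\qquad c^\pm G^\pm=f\cdot(uG^\pm).
\end{equation}
Define $M^\pm(f)[u]=[c^\pm]$. By \eqref{inner} and \eqref{cut}, this operator is well defined,
self-adjoint, and of norm at most $\sup|f|$. It is multiplicative in $f$ and covariant, $M^\pm(1)=1$, and
$M^\pm(f)=0$ if $f$ has finite support. The H\"older functions span a dense subalgebra of
$C(\Gamma\cup\partial\Gamma)$. So $M^+$ and $M^-$ extend to boundary structures.

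For $\xi\in\HH_E$, the current $c=J_f(\PP\xi,B)$ satisfies
\begin{equation}\label{inout}
2\pi i\,[c]=(M^+(f)-M^-(f))\xi,\qquad f\cdot\PP\xi=cG^++\PP(M^-(f)\xi).
\end{equation}
For $\xi=[u]$ this follows from $2\pi ic=c^+-c^-$ and \eqref{cut}. The general case follows by continuity.

\subsection{Decay estimates}
\begin{prop}\label{estimates}
There is $C>0$ such that for all $\xi\in\HH_E$ and all finitely supported rows $u,w$:
\begin{enumerate}
\item $\sup_k\|\one_{S_k}\cdot\PP\xi\|_0\le C\|\xi\|$;
\item $\limsup_kW_k(uG^\pm)\le C\|[u]\|^2$;
\item $\|\xi\|^2\le C\liminf_kW_k(\PP\xi)$;
\item $\limsup_k\sum_{g\in S_k}|\langle[u],\pi_E(g)[w]\rangle|^2\le C\|[u]\|^2\|[w]\|^2$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Put $x_k=\|\one_{S_k}\cdot\PP\xi\|_0^2$. Let $k\ge L_0$. For $g\in S_{k+K}$ choose $p\in S_k$ on a geodesic to $g$,
and evaluate \eqref{inout} at $g$ with $f=f_{p,1}$. Apply Lemma \ref{ehrling}, translated to $p$, and sum
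over $p$. Bounded overlap gives $\sum_p\|M^\pm(f_{p,1})\xi\|^2\le C\|\xi\|^2$. With Lemma \ref{current} we obtain
\begin{equation}\label{contraction}
x_{k+K}\le C_0\varepsilon^2\sum_me^{-t|m-k|}x_m+C_\varepsilon\|\xi\|^2,
\end{equation}
where $C_0$ does not depend on $\varepsilon$. Choose $\varepsilon$ with
$C_0\varepsilon^2\sum_{m\in\mathbb Z}e^{-t|m|/2}\le\frac12$. For $0<r\le t/2$, the number $A=\sup_ke^{-rk}x_k$ is finite and
satisfies $A\le\frac12A+C\|\xi\|^2$, with $C$ independent of $r$. Let $r\to0$.

(2) For large $k$ we have $f_{p,1}\cdot u=0$ for all $p\in S_k$. Using \eqref{cut} in place of \eqref{inout}, we
get \eqref{contraction} for $x_k=\|\one_{S_k}\cdot(uG^\pm)\|_0^2$, $\xi=[u]$ and large $k$. As before, $x_k$ is
bounded. Now take the upper limit in \eqref{contraction}.

(3) Put $\psi=\PP\xi$ and $\chi=\one_{B_k}$. For large $k$,
\[
\langle\xi,[u]\rangle=\tau((\chi\cdot\psi)BG^-u^*)=\tau\big(J_\chi(\psi,B)\,(uG^+)^*\big).
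\]
If $\chi(x)\ne\chi(y)$, then $d(x,y)\ge||x|-k|+||y|-k|$. As convolution by $e^{t|\cdot|/2}\cdot|B|$ is bounded on
$\ell^2$, we get $|\langle\xi,[u]\rangle|^2\le CW_k(\psi)W_k(uG^+)$. Use (2), and take the supremum over
$\|[u]\|\le1$.

(4) The coefficient is $(u\phi_Ew^*)(g)$, so it suffices to treat $uG^\pm w^*$. Put $X=G^\pm w^*=(wG^\mp)^*$. Let
$k,m$ be large, let $g\in S_{k+m}$, and let $p\in S_k$ lie on a geodesic to $g$. By \eqref{ongeodesic} and
\eqref{visual}, $f_{p,2}=1$ on $g\operatorname{supp}w$. So by \eqref{cut},
\[
(uG^\pm w^*)(g)=(c_pX)(g),\qquad c_p=J_{f_{p,2}}(uG^\pm,B).
\]
For every row $c$ we have $\|\one_{S_m}\cdot(cX)\|_0^2\le C\|c\|_t^2\,W_m(X)$, because $|xy|=m$ implies
$||y|-m|\le|x|$. Translating to $p$ and using Lemma \ref{current},
\[
\|\one_{S_{k+m}}\cdot(uG^\pm w^*)\|_0^2\le C\,W_k(uG^\pm)\,W_m(wG^\mp).
\]
Let $k$ and $m$ tend to infinity, and use (2).
\end{proof}

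\section{Proof of the Plancherel theorem}\label{sec8}

\subsection{Proof of Theorem \ref{main}}
Item (1) was obtained in Section \ref{sec7}. By Stieltjes inversion, the spectral resolution of $a$ is
$\phi_E\,dE$ on $\R\setminus F$. Hence for every bounded Borel function $h$,
\[
h(a)=\sum_{E\in F}h(E)\,p_E+\int_\R h(E)\,\phi_E\,dE
\]
pointwise on $\Gamma$. So $u\,h(a)\mapsto\big((h(E)up_E)_{E\in F},\,(h(E)[u])_{E\notin F}\big)$, for finitely supported
$u$, extends to an equivariant isometry. Its range is dense, which proves (3).

For (2), fix $E\notin F$ and put
\[
\ell(\xi,\zeta)=\limsup_k\Big(\sum_{g\in S_k}|\langle\xi,\pi_E(g)\zeta\rangle|^2\Big)^{1/2}.
\]
This expression is symmetric, and it is continuous in one variable when the other is tame. By Proposition
\ref{estimates}(1) the $\zeta_i$ are tame. The tame vectors form a subspace, which is invariant under
$\pi_E(\Gamma)$ and under its commutant. By Proposition \ref{estimates}(4),
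\begin{equation}\label{both}
\ell(\xi,\zeta)\le C\|\xi\|\|\zeta\|
\end{equation}
for classes of finitely supported rows. By continuity, \eqref{both} holds for such $\xi$ and all $\zeta$. By
continuity again, it holds for all $\xi$ and all tame $\zeta$.

Let $S\ne0$ be a projection in $\pi_E(\Gamma)'$, and let $\xi$ be a unit vector in its range. By Proposition
\ref{estimates}(3) and \eqref{both},
\[
1\le C\sum_i\ell(\xi,\zeta_i)^2=C\sum_i\ell(\xi,S\zeta_i)^2\le C'\sum_i\|S\zeta_i\|^2 .
\]
So an orthogonal family of nonzero invariant subspaces has at most $C'\sum_i\|\zeta_i\|^2$ members. Hence
$\pi_E$ is a finite sum of irreducible representations.\qed

\begin{proof}[Proof of Corollary \ref{torsionfree}]
By Theorem \ref{kernel}, each $p_E$ is a projection of $C^*_r(\Gamma)$. For a torsion-free hyperbolic group the
only such projections are $0$ and $1$ \cite{MY,Pu}. As $a$ is not a scalar, $p_E=0$.
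\end{proof}

\subsection{Proof of Theorem \ref{decay}}
The upper bound in (1) is Proposition \ref{estimates}(1). It shows that the spheres $S_m$ with
$|m-k|\ge R/2$ contribute at most $Ce^{-tR/2}\|\xi\|^2$ to $W_k(\PP\xi)$. So the lower bound follows from
Proposition \ref{estimates}(3), for large $R$.

For (2), projecting onto $\rho$ shows that tame vectors are dense. Fix a free ultrafilter, and let $q$ be the
limit along it of the sum in the statement divided by $k$. For tame $\zeta,\zeta'$ this is a bounded
sesquilinear form in $(\xi,\xi')$. It is invariant, because a translation changes $B_k$ only within boundedly many
spheres. By Schur's lemma it is a multiple of $\langle\xi,\xi'\rangle$. When all four vectors are tame, the
substitution $g\mapsto g^{-1}$ exchanges the two pairs. Hence
$q=\kappa\langle\xi,\xi'\rangle\overline{\langle\zeta,\zeta'\rangle}$ for a constant $\kappa$. Item (1), applied to a vector of
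$\rho$, shows that $\kappa>0$.

Fix a tame unit vector $\zeta_0$ and put $d_k=\sum_{|g|\le k}|\langle\zeta_0,\rho(g)\zeta_0\rangle|^2$. Then $d_k/k\to\kappa$ along
the ultrafilter. As the ultrafilter is arbitrary, $d_k\asymp k$ and the stated limit holds.\qed

\subsection{Proof of Theorem \ref{boundary}}
The structures $M^\pm$ were built in Section \ref{sec7}. For H\"older $f$, \eqref{inout} shows that
$M^+(f)-M^-(f)$ factors through the compact inclusion $A_t\to H^2$. If all these operators kill $\xi$, then by
Lemma \ref{injective} all currents of $\PP\xi$ lie in $\A B$. Proposition \ref{vanish} gives $\PP\xi=0$, so $\xi=0$.

Let $\mathcal M$ be the commutant of $\lambda_\Gamma^{\oplus n}$, and let $\mathbb E$ be the trace-preserving conditional
expectation onto $\{a\}'\cap\mathcal M$. On the continuous part of the decomposition, reduction theory \cite{Di} gives
\begin{equation}\label{commutant}
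\{a\}'\cap\mathcal M=\int^\oplus\pi_E(\Gamma)'\,dE .
\end{equation}
Let $b\in M_n(\C\Gamma)$ and $z=E\pm i\eta$. The operator $\frac\eta\pi\int G_zbG_z^*\,dE$ is an Abel mean of
$s\mapsto e^{\mp isa}be^{\pm isa}$. By the mean ergodic theorem it converges weakly to $\mathbb E(b)$ as $\eta\to0$.
Inserting a compactly supported continuous factor $h(E)$ in the integral multiplies the limit by $h(a)$, by the
Cauchy--Schwarz inequality. On a compact interval $I\subset\R\setminus F$, the functions
\[
m_\eta(E;u,u')=\frac\eta\pi\langle uG_zb,u'G_z\rangle_{\ell^2}
\]
are bounded by $C\|u\|_{H^2}\|u'\|_{H^2}$. They therefore converge weak-$*$ in $L^\infty(I)$ to
$\langle\mathbb E(b)_E[u],[u']\rangle$. This remains true if $u,u'\in H^2$ depend continuously on $E$.

Let $f$ be H\"older, let $u,u'$ be finitely supported, and let $c^\pm,c'^\pm$ be the associated rows in
\eqref{cut}. They are continuous in $E\in I$. For each $E$,
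\[
m_\eta(E;c^\pm,u')-m_\eta(E;u,c'^\pm)=\frac\eta\pi\langle J_f(uG_z,b),u'G_z\rangle_{\ell^2}+o(1),
\]
and this tends to $0$ by Lemma \ref{current}(1). So $\int^\oplus M^\pm(f)\,dE$ commutes with $\mathbb E(b)$. Since
$\mathbb E$ is normal, it commutes with all of \eqref{commutant}. Hence $M^\pm(f)\in\pi_E(\Gamma)''$ for almost every
$E$. It remains to let $f$ run through a countable total subset of $C(\partial\Gamma)$.\qed

\section{A remark about relative commutants}\label{sec9}

The von Neumann algebra $L(\Gamma)$ of a hyperbolic group is solid \cite{Oz}: the relative commutant of a
diffuse subalgebra is amenable. For the adjacency operator of a free group, the relative commutant is the
algebra that the operator generates \cite{Py}. Combining \eqref{commutant} with Theorem \ref{main} and Corollary
\ref{torsionfree} shows that the latter behavior is general, up to finite-dimensional fibers.

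\begin{coro}
Let $\Gamma$ be a torsion-free hyperbolic group and let $a=a^*\in\C\Gamma$ be non-scalar. Then $\{a\}'\cap L(\Gamma)$ is
a direct integral of finite-dimensional algebras over the spectrum of $a$. In particular it is of type I.
\end{coro}

\end{document}
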